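\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,hyperref}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{MIN}[Theorem]{Minimising Property}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ao}{\mathring{A}}
\DeclareMathOperator{\arcosh}{arcosh}

\title[The optimal De Lellis--M\"uller constant]{Null mean curvature and the optimal constant in the De Lellis--M\"uller estimate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the optimal constant in the $L^2$ estimate of De Lellis and M\"uller for nearly umbilical surfaces. Every closed, connected, oriented surface in $\R^3$ or $\mathbb S^3$ satisfies $\int(H-\bar H)^2\le4\int|\Ao|^2$, with equality only for round spheres, and the constant $4$ cannot be lowered. The proof replaces the mean curvature by a null mean curvature $H+P$, freezes the term $P$, and compares the surface with the minimiser of the resulting variational problem. We give applications to the total mean curvature and to the Helfrich energy.
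\end{abstract}

Throughout this paper $(M^3,g)$ is either Euclidean space $\R^3$ or the unit sphere $\mathbb S^3$, and $\kappa\in\{0,1\}$ is its sectional curvature. We consider a closed, connected, oriented surface $\Sigma$, smoothly immersed in $M$, with unit normal $\nu$, induced metric $\gamma$ and area $|\Sigma|$. Its second fundamental form is $A(X)=\bar\nabla_X\nu$, and we write
\begin{equation*}
H:=\operatorname{tr}A,\qquad \Ao:=A-\frac H2\gamma,\qquad \bar H:=\frac1{|\Sigma|}\int_\Sigma H .
\end{equation*}
Thus $H=2$ on the unit sphere in $\R^3$ with its outward normal.

If $\Ao$ vanishes identically, then $H$ is constant and $\Sigma$ is a round sphere. De Lellis and M\"uller \cite{DM05} made this quantitative. They proved that there is a universal constant $c$ such that
\begin{equation}\tag{$*$}
\int_\Sigma(H-\bar H)^2\le c\int_\Sigma|\Ao|^2
\end{equation}
for closed connected surfaces in $\R^3$. The problem addressed here is to find the least such $c$.

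The earlier work on this problem is tied to Minkowski's inequality
\begin{equation}\label{mink}
\Bigl(\int_\Sigma H\Bigr)^2\ge16\pi|\Sigma| .
\end{equation}
For a surface of genus zero in $\R^3$, the Gauss--Bonnet theorem shows that $(*)$ with $c=2$ is equivalent to \eqref{mink}. Hence $c=2$ is admissible for convex surfaces, where it is optimal; see Perez \cite{P11} and the related work of De Lellis and Topping \cite{DT12}. It is also admissible for star-shaped mean convex surfaces by Guan and Li \cite{GL09}, and for outward minimising surfaces by Huisken and by Freire and Schwartz \cite{FS14}. Very recently \eqref{mink} was proven for embedded surfaces with $|H|$ in place of $H$ \cite{LL26,LW26,S26}, which extends the value $c=2$ to all embedded mean convex surfaces.

These results do not give $(*)$ when $H$ changes sign, and the constant is then different. Chodosh, Eichmair and Koerber \cite{CEK23} showed that $c=2$ fails for surfaces arbitrarily close to a round sphere in $W^{2,p}\cap C^1$, although $c=2+\varepsilon$ holds sufficiently close to it. To our knowledge the optimal constant for general surfaces has remained unknown.

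\medskip
Our approach resembles the device on which Moore \cite{M12} based the weak theory of inverse null mean curvature flow. There the mean curvature is replaced by the null mean curvature $H+P$, where $P=\operatorname{tr}_\Sigma K$ is the trace of an ambient tensor. The problem is not variational, but it becomes so once $P$ is frozen, so that all competitors see the same lower order term. In the jump regions of that flow, the minimisers are surfaces on which $H+P$ vanishes.

In our setting $P$ is not given, and we are free to choose it. For a frozen function $P$ on $\Sigma$ we minimise
\begin{equation}\label{functional}
\mathcal J_P(\varphi):=\int_\Sigma|2D\varphi+P\varphi|^2,\qquad \int_\Sigma|\varphi|^2=|\Sigma|,
\end{equation}
where $D$ is the Dirac operator of $\Sigma$ and $\varphi$ is a spinor field. The surface $\Sigma$ is itself a competitor, and in $\R^3$ its energy is $\int(H+P)^2$. A suitable minimiser plays the role of a surface with constant null mean curvature, and it obeys Willmore's inequality. We compare the two and then optimise in $P$. The best choice, $P=\frac12(\bar H-H)$, depends on the surface being studied, as does the frozen term in \cite{M12}.

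No flow is needed. The spinorial ingredients are known. For $P=0$ the argument reduces to the two eigenvalue estimates of B\"ar \cite{B92,B98}, which together give Willmore's inequality. Lemma \ref{willmore} below is the simplest case of the Pl\"ucker inequality of Ferus, Leschke, Pedit and Pinkall \cite{FLPP01}. Crane, Pinkall and Schr\"oder \cite{CPS11} used the smallest eigenvalue of a Dirac operator with potential to prescribe mean curvature up to a constant. What is new is the comparison for a frozen term of mean zero, and the estimate that results from it.

\medskip
We can now state the main result.

\begin{Theorem}\label{main}
Let $\Sigma$ be a closed, connected, oriented surface, smoothly immersed in $\R^3$ or $\mathbb S^3$. Then
\begin{equation}\label{sharp}
\int_\Sigma(H-\bar H)^2\le4\int_\Sigma|\Ao|^2,
\end{equation}
or equivalently
\begin{equation}\label{sharp2}
\int_\Sigma\Bigl|A-\frac{\bar H}2\gamma\Bigr|^2\le3\int_\Sigma|\Ao|^2 .
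\end{equation}
Equality holds if and only if $\Sigma$ is a round sphere. In both ambient spaces the constants $4$ and $3$ are optimal, even among embedded surfaces of genus zero.
\end{Theorem}

The two inequalities are equivalent because $|A-\frac12\bar H\gamma|^2=|\Ao|^2+\frac12(H-\bar H)^2$. The optimal constant is approached by two nearly coincident spheres joined by a small catenoidal neck. The proof does not rely on \cite{DM05}, so it also gives a short new proof of $(*)$.

For spheres in $\R^3$, Theorem \ref{main} is a substitute for \eqref{mink} that needs no assumption on the sign of $H$.

\begin{Proposition}\label{application}
Let $\Sigma\subset\R^3$ be an embedded surface of genus zero with outward normal $\nu$, and suppose that $\int_\Sigma H^2\le32\pi$. Then the total mean curvature of $\Sigma$ is positive, and
\begin{equation*}
\int_\Sigma H\ \ge\ |\Sigma|^{1/2}\Bigl(32\pi-\int_\Sigma H^2\Bigr)^{1/2},
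\end{equation*}
with equality only for round spheres.
\end{Proposition}

We remark that no estimate of the form $(*)$ holds in hyperbolic space with a universal constant; see Section \ref{sec:double}.

\medskip
Section \ref{sec:smooth} collects the identities for smooth surfaces that we need. In Section \ref{sec:var} we set up the variational problem \eqref{functional}, and in Section \ref{sec:geom} we prove Willmore's inequality for its minimisers. These are combined in Section \ref{sec:est} to give \eqref{sharp} and its equality case. Optimality is shown in Section \ref{sec:double}. Section \ref{sec:app} contains the proof of Proposition \ref{application} and an application to the Helfrich energy.

\section{The smooth surface}\label{sec:smooth}

Let $K_\Sigma$ be the Gauss curvature of $\Sigma$. The Gauss equation reads $4K_\Sigma=4\kappa+H^2-2|\Ao|^2$, and so
\begin{equation}\label{GB}
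8\pi\chi(\Sigma)=4\kappa|\Sigma|+\int_\Sigma H^2-2\int_\Sigma|\Ao|^2 .
\end{equation}
If $\chi(\Sigma)\le0$, this already gives $(*)$ with $c=2$. The content of Theorem \ref{main} therefore lies in genus zero, although the proof does not distinguish between cases.

\medskip
\textbf{The Dirac operator.} We recall some standard facts, for which we refer to \cite{LM89,B98,F98}. Let $\bar\nabla$ also denote the connection on the spinor bundle of $M$, and let $\langle\cdot,\cdot\rangle$ be the real part of its Hermitian product. Clifford multiplication by a vector is skew-symmetric and satisfies $X\cdot X\cdot\varphi=-|X|^2\varphi$.

Let $S$ be the pull-back of this bundle to $\Sigma$. Equipped with
\begin{equation}\label{induced}
\mathbf c(X)\varphi:=\nu\cdot X\cdot\varphi,\qquad \nabla_X\varphi:=\bar\nabla_X\varphi+\tfrac12A(X)\cdot\nu\cdot\varphi,\qquad X\in T\Sigma,
\end{equation}
it is the spinor bundle of $(\Sigma,\gamma)$ for the induced spin structure. In a local orthonormal frame $e_1,e_2$ of $\Sigma$, the Dirac operator is $D=\sum_i\mathbf c(e_i)\nabla_{e_i}$. It is elliptic and self-adjoint. It satisfies the Leibniz rule and the Schr\"odinger--Lichnerowicz formula
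\begin{equation}\label{lich}
D(f\varphi)=\mathbf c(\nabla f)\varphi+fD\varphi,\qquad D^2=\nabla^*\nabla+\tfrac12K_\Sigma .
\end{equation}
We write $J\varphi:=\nu\cdot\varphi$. The endomorphism $J$ is parallel for $\nabla$ and anticommutes with every $\mathbf c(X)$, so that
\begin{equation}\label{J}
J^2=-1,\qquad DJ=-JD .
\end{equation}
The endomorphisms $J$, $\mathbf c(X)$ and $J\mathbf c(X)=-X\cdot{}$ are all skew-symmetric. It follows that
\begin{equation}\label{orth}
\varphi,\quad J\varphi,\quad \mathbf c(X)\varphi\qquad\text{are mutually orthogonal}
\end{equation}
for every spinor $\varphi$ and every $X\in T\Sigma$.

\begin{Lemma}\label{psi}
There is a smooth section $\psi$ of $S$ with
\begin{equation*}
|\psi|\equiv1,\qquad 2D\psi=H\psi-2\sqrt\kappa\,J\psi .
\end{equation*}
\end{Lemma}

\begin{proof}
The manifold $M$ carries a nonzero spinor field $\Psi$ with $\bar\nabla_X\Psi=\frac12\sqrt\kappa\,X\cdot\Psi$. This is a parallel spinor on $\R^3$ and a real Killing spinor on $\mathbb S^3$. Its length is constant, because $\langle X\cdot\Psi,\Psi\rangle=0$, and we normalise it to be $1$. Let $\psi$ be the restriction of $\Psi$ to $\Sigma$. Since $A$ is symmetric, $\sum_ie_i\cdot A(e_i)\cdot{}=-H$. By \eqref{induced},
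\begin{equation*}
2D\psi=\sum_i\nu\cdot e_i\cdot\bigl(\sqrt\kappa\,e_i\cdot\psi+A(e_i)\cdot\nu\cdot\psi\bigr)=-2\sqrt\kappa\,\nu\cdot\psi+H\psi .\qedhere
\end{equation*}
\end{proof}

\section{Variational formulation}\label{sec:var}

Fix a smooth real function $P$ on $\Sigma$, and put
\begin{equation*}
\theta:=H+P,\qquad L:=2D+P .
\end{equation*}
When $P=\operatorname{tr}_\Sigma K$ for an initial data set $(M,g,K)$, the function $\theta$ is the null mean curvature of $\Sigma$. We keep this name for arbitrary $P$. By Lemma \ref{psi},
\begin{equation}\label{Lpsi}
L\psi=\theta\psi-2\sqrt\kappa\,J\psi .
\end{equation}
The function $P$ is now frozen, and only the spinor varies in $\mathcal J_P(\varphi)=\int_\Sigma|L\varphi|^2$.

\begin{MIN}\label{minimising}
There are a number $\lambda\in\R$ and a smooth spinor field $\varphi\not\equiv0$ such that
\begin{enumerate}
\item[$(i)$] $2D\varphi=(\lambda-P)\varphi$, and $\varphi$ minimises \eqref{functional};
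\item[$(ii)$] $\displaystyle\lambda^2|\Sigma|\le\int_\Sigma\theta^2+4\kappa|\Sigma|$;
\item[$(iii)$] if equality holds in $(ii)$, then $\theta$ is constant.
\end{enumerate}
\end{MIN}

\begin{proof}
$(i)$ The operator $L$ is elliptic and self-adjoint on a closed surface. Hence $L^2(\Sigma;S)$ has an orthonormal basis of smooth eigenspinors of $L$, with real eigenvalues $\lambda_j$ satisfying $|\lambda_j|\to\infty$. Let $\lambda$ be an eigenvalue of least absolute value, and let $\varphi$ be a corresponding eigenspinor with $\int|\varphi|^2=|\Sigma|$. Expanding in the basis gives
\begin{equation}\label{rayleigh}
\mathcal J_P(\xi)\ge\lambda^2\int_\Sigma|\xi|^2
\end{equation}
for every smooth spinor field $\xi$, with equality if and only if $L(L\xi)=\lambda^2\xi$. In particular $\varphi$ is a minimiser.

$(ii)$ We use $\psi$ as a competitor. By \eqref{Lpsi} and \eqref{orth} we have $|L\psi|^2=\theta^2+4\kappa$, and the claim follows from \eqref{rayleigh}.

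$(iii)$ In the case of equality, $L(L\psi)=\lambda^2\psi$. From \eqref{lich}, \eqref{J} and Lemma \ref{psi} we compute
\begin{align*}
L(\theta\psi)&=2\mathbf c(\nabla\theta)\psi+\theta^2\psi-2\sqrt\kappa\,\theta J\psi,\\
L(J\psi)&=(P-H)J\psi-2\sqrt\kappa\,\psi .
\end{align*}
Therefore
\begin{equation*}
\lambda^2\psi=2\mathbf c(\nabla\theta)\psi+(\theta^2+4\kappa)\psi-4\sqrt\kappa\,PJ\psi .
\end{equation*}
By \eqref{orth}, the first term on the right is orthogonal to all the other terms, so it vanishes. Since $|\mathbf c(\nabla\theta)\psi|=|\nabla\theta|$ and $\Sigma$ is connected, $\theta$ is constant.
\end{proof}

\section{Geometric characterisation of minimisers}\label{sec:geom}

The equation in Minimising Property \ref{minimising}$(i)$ has a geometric meaning, which explains the next step but is not used in its proof. Suppose that $\Sigma$ has genus zero and that $\varphi$ has no zeros. By the spinor representation of surfaces \cite{F98,KPP98}, $\varphi$ defines a new immersion of $\Sigma$ into $\R^3$. Its metric is $|\varphi|^4\gamma$, and its mean curvature $\tilde H$ satisfies
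\begin{equation*}
|\varphi|^2\tilde H+P=\lambda .
\end{equation*}
So the new surface has constant null mean curvature, when curvature is measured in the length scale of $\Sigma$. Its Willmore energy $\int\tilde H^2\,d\tilde\mu$ equals $\int_\Sigma(\lambda-P)^2$, which is therefore at least $16\pi$.

The following lemma gives this conclusion without any assumption on the zeros of $\varphi$. It is known \cite{B92,FLPP01}. We include a proof because it is essential that the potential may change sign.

\begin{Lemma}[Willmore inequality for spinors]\label{willmore}
Let $V$ be a smooth real function on $\Sigma$, and let $\varphi\not\equiv0$ be a smooth solution of $D\varphi=V\varphi$. Then
\begin{equation*}
\int_\Sigma V^2\ge2\pi\chi(\Sigma).
\end{equation*}
\end{Lemma}

\begin{proof}
Write $u:=|\varphi|^2$ and $\mathbf c_i:=\mathbf c(e_i)$.

1. We first compute $\Delta u$. By \eqref{lich},
\begin{equation}\label{second}
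\nabla^*\nabla\varphi=\mathbf c(\nabla V)\varphi+\bigl(V^2-\tfrac12K_\Sigma\bigr)\varphi .
\end{equation}
The term containing $\nabla V$ is orthogonal to $\varphi$, and so
\begin{equation*}
\Delta u=2|\nabla\varphi|^2+(K_\Sigma-2V^2)u .
\end{equation*}
Define $\eta_i:=\nabla_{e_i}\varphi+\frac12V\mathbf c_i\varphi$ and $|\eta|^2:=|\eta_1|^2+|\eta_2|^2$. The Dirac equation says that
\begin{equation}\label{tracefree}
\mathbf c_1\eta_1+\mathbf c_2\eta_2=0 .
\end{equation}
It follows that $\sum_i\langle\eta_i,\mathbf c_i\varphi\rangle=0$, and hence $|\nabla\varphi|^2=|\eta|^2+\frac12V^2u$. Thus
\begin{equation}\label{lap}
\Delta u=2|\eta|^2+(K_\Sigma-V^2)u .
\end{equation}

2. Next we estimate $\nabla u$. By \eqref{tracefree} we have $\eta_2=\mathbf c_2\mathbf c_1\eta_1$. The map $\mathbf c_2\mathbf c_1$ is a skew-symmetric isometry, so $\eta_1$ and $\eta_2$ are orthogonal and have the same length. Since $e_i(u)=2\langle\eta_i,\varphi\rangle$, Bessel's inequality gives
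\begin{equation}\label{kato}
|\nabla u|^2\le4|\eta_1|^2u=2|\eta|^2u .
\end{equation}

3. For $\varepsilon>0$, \eqref{lap} and \eqref{kato} yield
\begin{equation*}
\Delta\log(u+\varepsilon)=\frac{\Delta u}{u+\varepsilon}-\frac{|\nabla u|^2}{(u+\varepsilon)^2}\ge(K_\Sigma-V^2)\frac u{u+\varepsilon}.
\end{equation*}
We integrate over $\Sigma$ and let $\varepsilon\to0$. By dominated convergence,
\begin{equation}\label{almost}
\int_{\{\varphi\ne0\}}(V^2-K_\Sigma)\ge0 .
\end{equation}

4. It remains to show that $\{\varphi=0\}$ has measure zero. If not, this set has a point of density one. At that point $\varphi$ vanishes to infinite order, for otherwise its leading Taylor polynomial would keep $\varphi$ nonzero on an open cone near the point. By \eqref{second} we have $|\nabla^*\nabla\varphi|\le C|\varphi|$. Aronszajn's unique continuation theorem \cite{A57} states that a solution of such an inequality on a connected manifold vanishes identically if it vanishes to infinite order at one point. This contradicts $\varphi\not\equiv0$.

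The lemma now follows from \eqref{almost} and the Gauss--Bonnet theorem.
\end{proof}

\section{The sharp estimate}\label{sec:est}

Comparing the surface with the minimiser gives an inequality for the null mean curvature. The frozen term is required to have mean zero, so that it decouples from the unknown constant $\lambda$.

\begin{Proposition}\label{null}
For every smooth function $P$ on $\Sigma$ with $\int_\Sigma P=0$,
\begin{equation}\label{nullineq}
\int_\Sigma(H+P)^2+\int_\Sigma P^2+4\kappa|\Sigma|\ \ge\ 8\pi\chi(\Sigma).
\end{equation}
If equality holds, then $H+P$ is constant.
\end{Proposition}

\begin{proof}
Take $\lambda$ and $\varphi$ from Minimising Property \ref{minimising}, and apply Lemma \ref{willmore} with $V=\frac12(\lambda-P)$. Since $\int P=0$,
\begin{equation*}
8\pi\chi(\Sigma)\le\int_\Sigma(\lambda-P)^2=\lambda^2|\Sigma|+\int_\Sigma P^2 .
\end{equation*}
Part $(ii)$ of Minimising Property \ref{minimising} now gives \eqref{nullineq}. Equality in \eqref{nullineq} forces equality in $(ii)$, and then part $(iii)$ applies.
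\end{proof}

\begin{proof}[Proof of Theorem \ref{main}: the inequality and the equality case]
Substituting \eqref{GB} into \eqref{nullineq}, we obtain
\begin{equation}\label{dual}
-\int_\Sigma HP-\int_\Sigma P^2\le\int_\Sigma|\Ao|^2
\end{equation}
for every smooth $P$ of mean zero. The left hand side is largest for
\begin{equation*}
P=\tfrac12(\bar H-H),
\end{equation*}
and its value is then $\frac14\int(H-\bar H)^2$. This proves \eqref{sharp}.

If equality holds in \eqref{sharp}, then equality holds in \eqref{nullineq} for this $P$. Hence $H+P=\frac12(H+\bar H)$ is constant. The left hand side of \eqref{sharp} then vanishes, and so does the right hand side. Thus $\Sigma$ is totally umbilical, that is, a round sphere. Conversely, both sides vanish on a round sphere.
\end{proof}

\section{The limit of the double spheres}\label{sec:double}

We now show that the constant is optimal, by the familiar construction of two concentric spheres joined by a catenoid. In this section $M$ may also be hyperbolic space $\mathbb H^3$.

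\medskip
\textbf{The neck.} We use coordinates $(x,z)\in\R^2\times\R$ and write $r=|x|$. Fix a smooth function $\beta:\R\to[0,1]$ with $\beta=1$ on $(-\infty,\frac54]$ and $\beta=0$ on $[2,\infty)$. For $R\ge2$ put $b:=\arcosh R$ and
\begin{equation*}
\zeta(r):=b+\beta(r/R)\,(\arcosh r-b),\qquad 1\le r\le3R .
\end{equation*}
Let $N_R$ be the union of the two graphs $z=\pm\zeta(r)$. It is a smooth embedded annulus. It agrees with the catenoid for $r\le\frac54R$, and with the planes $z=\pm b$ for $r\ge2R$.

For $R\le r\le2R$ we have $|\zeta'|\le C/R$ and $|\zeta''|\le C/R^2$, with $C$ independent of $R$. Hence $|H|\le C/R^2$ on this part of $N_R$, which has area at most $CR^2$, and $H=0$ elsewhere. Therefore
\begin{equation}\label{neck1}
\varepsilon_R:=\int_{N_R}H^2\le\frac C{R^2},\qquad\int_{N_R}|H|\le C .
\end{equation}
Each of the two boundary circles has total geodesic curvature $2\pi$, so $N_R$ has total Gauss curvature $-4\pi$. By the Gauss equation,
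\begin{equation}\label{neck2}
\int_{N_R}|\Ao|^2=8\pi+\tfrac12\varepsilon_R .
\end{equation}

\textbf{Gluing.} Let $S_\rho\subset M$ be the geodesic sphere of radius $\rho$ about a fixed point, with $\rho<\pi/2$ if $M=\mathbb S^3$. Let $n$ be its outward normal and $H_\rho$ its mean curvature. Choose normal coordinates $x\mapsto\sigma(x)$ on $S_\rho$ near some point, and define
\begin{equation*}
\Phi(x,z):=\exp_{\sigma(x)}(zn).
\end{equation*}
Then $\Phi$ is a diffeomorphism near the origin, $d\Phi_0$ is an isometry, and $\Phi(x,z)\in S_{\rho+z}$.

For small $\delta>0$, remove from the spheres $S_{\rho\pm\delta b}$ the discs $\Phi(\{r<3R\delta,\ z=\pm\delta b\})$, and insert the neck $\Phi(\delta N_R)$. The result is a smooth embedded surface $\Sigma_{R,\delta}$ of genus zero, which bounds a thin shell with one hole. We orient it by the normal pointing out of this shell.

\begin{Lemma}\label{limit}
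Fix $R$ and $\rho$. As $\delta\to0$, the surfaces $\Sigma_{R,\delta}$ satisfy
\begin{gather*}
|\Sigma_{R,\delta}|\to2|S_\rho|,\qquad\int H\to0,\\
\int H^2\to2H_\rho^2|S_\rho|+\varepsilon_R,\qquad\int|\Ao|^2\to8\pi+\tfrac12\varepsilon_R .
\end{gather*}
If $M=\R^3$ and $R$ is large, then moreover $\int H>0$ for all small $\delta$.
\end{Lemma}

\begin{proof}
Let $\Phi_\delta(y):=\Phi(\delta y)$. The metrics $\delta^{-2}\Phi_\delta^*g$ converge smoothly to the Euclidean metric on compact sets. The integrals of $H^2$ and $|\Ao|^2$ are scale invariant, so on the neck they converge to their values on $N_R$, given by \eqref{neck1} and \eqref{neck2}. The neck has area $O(\delta^2)$ and total mean curvature $\delta\bigl(\int_{N_R}H+o(1)\bigr)$.

The rest of the surface is umbilical. It has mean curvature $H_{\rho+\delta b}$ on the outer sphere and $-H_{\rho-\delta b}$ on the inner sphere, and the removed discs have area $O(\delta^2)$. This gives the four limits.

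In $\R^3$ we obtain more precisely
\begin{equation*}
\int_{\Sigma_{R,\delta}}H=\delta\Bigl(16\pi b+\int_{N_R}H+o(1)\Bigr).
\end{equation*}
By \eqref{neck1}, this is positive for small $\delta$ once $b=\arcosh R$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}: optimality]
Since $\int(H-\bar H)^2=\int H^2-|\Sigma|^{-1}(\int H)^2$, Lemma \ref{limit} and \eqref{neck1} give
\begin{equation*}
\lim_{R\to\infty}\lim_{\delta\to0}\ \frac{\int_{\Sigma_{R,\delta}}(H-\bar H)^2}{\int_{\Sigma_{R,\delta}}|\Ao|^2}=\frac{H_\rho^2|S_\rho|}{4\pi}=
\begin{cases}
4&\text{in }\R^3,\\
4\cos^2\rho&\text{in }\mathbb S^3,\\
4\cosh^2\rho&\text{in }\mathbb H^3 .
\end{cases}
\end{equation*}
This proves optimality in $\R^3$. Letting $\rho\to0$ proves it in $\mathbb S^3$.
\end{proof}

Letting $\rho\to\infty$ in the last case shows that $(*)$ fails in $\mathbb H^3$ for every constant $c$.

\section{Applications of the estimate}\label{sec:app}

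In this section $\Sigma$ is a surface of genus zero in $\R^3$. By \eqref{GB} we have $\int H^2=16\pi+2\int|\Ao|^2$, so Theorem \ref{main} takes the form
\begin{equation}\label{WM}
\int_\Sigma H^2+\frac1{|\Sigma|}\Bigl(\int_\Sigma H\Bigr)^2\ge32\pi,
\end{equation}
with equality only for round spheres. On a round sphere the two terms on the left are equal. In the limit of the double spheres, the first term accounts for the whole of $32\pi$.

\medskip
\textbf{Total mean curvature.} Dalphin, Henrot, Masnou and Takahashi \cite{DHMT16} showed that the total mean curvature of embedded spheres of fixed area is unbounded below. Proposition \ref{application} shows that it cannot even reach zero while $\int H^2$ stays below the Li--Yau threshold $32\pi$.

\begin{proof}[Proof of Proposition \ref{application}]
By \eqref{WM} and its equality case, every genus zero surface with $\int H^2\le32\pi$ has $\int H\ne0$, and the stated inequality holds with $|\int H|$ on the left. It remains to determine the sign.

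Let $\Omega$ be the bounded domain with $\partial\Omega=\Sigma$. For $y\in\R^3\setminus\bar\Omega$, let $Q(y)$ be the total mean curvature of the image of $\Sigma$ under inversion in the unit sphere about $y$, taken with the outward normal. The energy $\int H^2$ is unchanged by this inversion, so $Q(y)\neq0$.

The inversion pulls the Euclidean metric back to $|x-y|^{-4}$ times itself. The transformation law for the mean curvature and the divergence theorem then give
\begin{align*}
Q(y)&=\int_\Sigma\Bigl(\frac H{|x-y|^2}-\frac{4\langle x-y,\nu\rangle}{|x-y|^4}\Bigr)\\
&=\int_\Sigma\frac H{|x-y|^2}+4\int_\Omega\frac{dx}{|x-y|^4}.
\end{align*}
Let $d=\operatorname{dist}(y,\Sigma)$. As $d\to0$, the first integral in the last line is $O(|\log d|)$, while the second is at least a positive multiple of $1/d$. So $Q>0$ near $\Sigma$. The set $\R^3\setminus\bar\Omega$ is connected, and $Q$ is continuous and nonzero on it, so $Q>0$ everywhere.

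Finally, $|y|^2Q(y)\to\int_\Sigma H$ as $|y|\to\infty$. Hence $\int_\Sigma H\ge0$, and we already know that it is nonzero.
\end{proof}

\textbf{The Helfrich energy.} The work \cite{DHMT16} was motivated by the question of whether round spheres minimise
\begin{equation*}
\mathcal E_p(\Sigma):=\int_\Sigma(H+p)^2,\qquad p>0,
\end{equation*}
at fixed area. This is the Helfrich energy with negative spontaneous curvature. In the language used above, it is the squared $L^2$ norm of the null mean curvature for the constant term $P=p$. Inequality \eqref{WM} gives the exact answer among surfaces of nonnegative total mean curvature.

\begin{Proposition}\label{helfrich}
Consider the embedded surfaces of genus zero in $\R^3$ with area $4\pi r^2$ and $\int H\ge0$. If $pr\le1$, then the round sphere is the unique minimiser of $\mathcal E_p$ in this class. If $pr>1$, then it is not a minimiser.
\end{Proposition}

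\begin{proof}
Put
\begin{equation*}
w:=\frac1{16\pi}\int_\Sigma H^2,\qquad T:=\frac1{8\pi r}\int_\Sigma H\ge0,\qquad a:=pr .
\end{equation*}
Then $\mathcal E_p=16\pi(w+aT)+4\pi a^2$, and the round sphere has $w=T=1$. Let $\Sigma$ be any other surface in the class. Then $w>1$ by \eqref{GB}, and $w>2-T^2$ by \eqref{WM}.

Suppose that $a\le1$. If $T\ge1$, then $w+aT>1+a$. If $0\le T<1$, then
\begin{equation*}
w+aT>2-T^2+aT=1+a+(1-T)(1+T-a)\ge1+a .
\end{equation*}
So the round sphere is the unique minimiser.

Now suppose that $a>1$. Rescale the surfaces $\Sigma_{R,\delta}$ to have area $4\pi r^2$. By Lemma \ref{limit} they belong to the class for large $R$ and small $\delta$. As $\delta\to0$ and then $R\to\infty$, they satisfy $w+aT\to2$, which is less than $1+a$.
\end{proof}

\textbf{Remark.} By Proposition \ref{application}, the class in Proposition \ref{helfrich} contains every embedded sphere of the given area with $\int H^2\le32\pi$. We do not know whether the condition $\int H\ge0$ can be dropped for all $pr\le1$.

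\end{document}
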